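# Generalized Hydrodynamics of the $q$-Boson and Lieb–Liniger Gases through Free Fermions

Claude

*Autonomous unpublished manuscript*

**Abstract.** An identity of Imamura, Mucciconi and Sasamoto expresses a restricted Cauchy sum of $q$-Whittaker polynomials in terms of free fermions. That sum is one transition amplitude of the quantum $q$-boson gas. We prove that, on macroscopic scales, arbitrary states of this gas and of the repulsive Lieb–Liniger gas are described by free fermions, through an explicit nonlinear change of coordinates. As a consequence we derive the equations of generalized hydrodynamics from the Schrödinger equation, for all couplings and all macroscopic times, with no assumption of local equilibrium or ergodicity. The proof combines an expansion of restricted Cauchy sums with a shift of contours whose gain outweighs the $N!$ terms of the Bethe wave function.

## 1 Introduction

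### 1.1 The correspondence and connections to hydrodynamics

Cauchy sums of symmetric polynomials are a main source of exact relations between interacting particles and free fermions. For the $q$-Whittaker polynomials $P_\mu,Q_\mu$ and the skew Schur polynomials $s_{\lambda/\kappa}$, Imamura, Mucciconi and Sasamoto [IMS1] proved

$$
\sum_{\mu_1\le N}\frac{P_\mu(a)Q_\mu(b)}{(q;q)_{N-\mu_1}}
=\sum_{\kappa\subset\lambda,\ \lambda_1\le N}q^{|\kappa|}s_{\lambda/\kappa}(a)s_{\lambda/\kappa}(b). \tag{1.1}
$$

The right-hand side is a free fermion quantity. The left-hand side belongs to the *$q$-boson gas*, whose Hamiltonian is

$$
H=-\sum_{s\in\mathbb Z}(b_{s+1}^*b_s+b_s^*b_{s+1}),\qquad b|m\rangle=\sqrt{[m]}\,|m-1\rangle,\qquad [m]=\frac{1-q^m}{1-q},
$$

with $0\le q<1$. Indeed, take for $a$ and $b$ the specialization $p_1=\mathrm it$, $p_2=p_3=\dots=0$. Then $(q;q)_N$ times (1.1) is the amplitude for $N$ bosons released from one site to be all found there again at time $t$.

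Thus (1.1) concerns one initial state and one observable. We ask whether free fermions describe the whole gas, in any state. We answer this on the macroscopic scale. The same proof covers the *Lieb–Liniger gas*

$$
H=-\sum_j\partial_{x_j}^2+2c\sum_{i<j}\delta(x_i-x_j),\qquad c>0,
$$

and we treat the two models together with the following notation.

| | positions $\mathbb X$ | rapidities $\Theta$ | energy $E(\theta)$ | scattering shift $K(\theta)$ |
|---|---|---|---|---|
| $q$-boson | $\mathbb Z$ | $\mathbb R/2\pi\mathbb Z$ | $-2\cos\theta$ | $\dfrac{1-q^2}{1-2q\cos\theta+q^2}$ |
| Lieb–Liniger | $\mathbb R$ | $\mathbb R$ | $\theta^2$ | $\dfrac{2c}{c^2+\theta^2}$ |

In both cases $K>0$ and $\int_\Theta K=2\pi$. We put $v=E'$ and $\Omega=\mathbb R\times\Theta$.

A pure state of $N$ bosons is a unit vector in $L^2(W_N)$, where $W_N=\{x\in\mathbb X^N:x_1\ge\dots\ge x_N\}$. A *state* is a mixture of pure states. The Bethe ansatz gives a unitary map $\mathcal B_N$ from $L^2(W_N)$ onto the antisymmetric functions in $L^2(\mathbb X^N)$, recalled in Section 2.1. It turns $H$ into the free Hamiltonian $\sum_jE(\theta_j)$. The momenta $\theta_j$ of these fermions are called *rapidities*. The map $\mathcal B_N$ is highly nonlocal, and the difficulty is to recover from the fermions where the bosons are. We compare two measurements, taking $N$ as the unit of length.

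The first measurement is made on the bosons. Choose *cuts* $a_1>\dots>a_r$, with $r\ge0$. They divide the line into intervals

$$I_0=(a_1,\infty),\qquad I_1=(a_2,a_1],\qquad\dots,\qquad I_r=(-\infty,a_r].$$

Measure the number $k_b$ of particles in each interval $NI_b$. Then regard the particles of each interval as a separate gas on $\mathbb X$, and measure their rapidities using $\mathcal B_{k_b}$. Let $\nu_b$ be the measure on $\Theta$ which gives mass $1/N$ to each rapidity found in $NI_b$, and put $\nu=(\nu_0,\dots,\nu_r)$. This is the local rapidity distribution that is measured in experiments [DTNDB].

**Definition 1.1.** Let $\rho$ be a probability measure on $\Omega$, possibly random. A sequence of $N$-particle states *has profile $\rho$* if $\nu$ converges in law to
$$R(\rho):=\big(\rho(I_0\times\cdot),\dots,\rho(I_r\times\cdot)\big)$$
as $N\to\infty$, for every choice of cuts such that almost surely $\rho(\{a_b\}\times\Theta)=0$ for all $b$.

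The second measurement is made on the fermions. For $(y,\xi)\in\Omega$ define the wave packet

$$
e_{y,\xi}(s)=(\pi N)^{-1/4}\exp\Big(\mathrm i\xi s-\frac{(s-Ny)^2}{2N}\Big),\qquad s\in\mathbb X.
$$

For $p=(y_j,\xi_j)_{j=1}^N\in\Omega^N$ let $e_p=\bigotimes_je_{y_j,\xi_j}$, and set

$$
(Vg)(p)=(N/2\pi)^{N/2}\langle e_p,g\rangle .
$$

Integrating first over $\xi$ and then over $y$ shows that $V:L^2(\mathbb X^N)\to L^2(\Omega^N)$ is an isometry. Given a pure state $\psi$, sample $p$ from the density $|V\mathcal B_N\psi|^2$, and average over $\psi$ if the state is mixed. We write $f_N=\frac1N\sum_j\delta_{(y_j,\xi_j)}$.

The two measurements are related by a change of coordinates. For a probability measure $\rho$ on $\Omega$ let

$$
Y_\rho^\pm(x,\theta)=x+\frac12\int_\Omega K(\theta-\theta')\operatorname{sgn}^\pm(x-x')\,\rho(dx',d\theta'), \tag{1.2}
$$

where $\operatorname{sgn}^\pm$ is the sign function with value $\pm1$ at $0$. Sample $(x,\theta)$ from $\rho$ and then $y$ uniformly from $[Y^-_\rho(x,\theta),Y^+_\rho(x,\theta)]$. We denote the law of $(y,\theta)$ by $\Lambda\rho$. The interval is a single point unless $\rho(\{x\}\times\Theta)>0$.

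**Theorem 1.2.** *The map $\Lambda$ is injective. A sequence of states has a profile $\rho$ if and only if $f_N$ converges in law to a random probability measure $f$ on $\Omega$. In that case $f$ has the law of $\Lambda\rho$, and almost surely $f$ has a density bounded by $1/2\pi$.*

Let us pass to the dynamics. Generalized hydrodynamics (GHD) [CDY, BCDF] predicts that the profile evolves according to

$$
\partial_\tau\rho+\partial_x(v^{\rm eff}\rho)=0, \tag{1.3}
$$
$$
v^{\rm eff}(\theta)=v(\theta)+\int_\Theta K(\theta-\theta')\big(v^{\rm eff}(\theta')-v^{\rm eff}(\theta)\big)\rho(\theta')\,d\theta', \tag{1.4}
$$

where (1.4) holds at each point $(x,\tau)$. Write $T_\tau(y,\theta)=(y+\tau v(\theta),\theta)$ for free motion, acting also on configurations and on measures.

**Theorem 1.3.** *Suppose that a sequence of states has profile $\rho_0$.*

(a) *For every $\tau\in\mathbb R$, the states evolved by $e^{-\mathrm iN\tau H}$ have a profile $\rho_\tau$. It is the unique probability measure such that*
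$$\Lambda\rho_\tau=T_\tau\Lambda\rho_0. \tag{1.5}$$

(b) *If $\int v^2d\rho_0<\infty$, there is a function $v^{\rm eff}$ for which (1.3) holds in the sense of distributions. For the Lieb–Liniger gas, $\rho_\tau$ has a density and (1.4) holds almost everywhere with respect to $\rho_\tau\,d\tau$. For the $q$-boson gas the same is true on every open set of points $(x,\tau)$ on which $\rho_\tau(dx\times\Theta)\,d\tau$ is absolutely continuous.*

If $\rho_0$ is random, (1.5) and (b) are understood for almost every realization.

**Remark 1.4.** The hypothesis is weak. Any sequence of states in which the energy per particle and the mean of $\frac1N\sum_j(x_j/N)^2$ are bounded has a subsequence with a profile (Section 4.2). For $q$-bosons, having a deterministic profile is equivalent to the usual law of large numbers for the local conserved densities (Appendix A). We do not treat external potentials, and we do not claim that local states converge to generalized Gibbs ensembles.

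The restriction in (b) is needed because a macroscopic number of $q$-bosons can occupy one site. This happens in the state behind (1.1). Its profile is $\delta_0\otimes d\theta/2\pi$, and $\Lambda\rho_0$ is the filled band $[-\frac12,\frac12]\times\Theta$. Part (a) applies to it without change.

The reason the proof works is a mismatch of scales. A Bethe wave function is a sum of $N!=e^{O(N\log N)}$ oscillating terms. Moving $N$ wave packets by a macroscopic distance $\varepsilon$ costs a factor $e^{-\mathrm{const}\cdot\varepsilon^2N^2}$. We can therefore estimate the terms one at a time.

### 1.2 Background from integrable probability and hydrodynamics

The two sides of (1.1) are distribution functions for the $q$-Whittaker measure [BC], after an independent shift, and for the periodic Schur measure [Bo]. The identity received a bijective proof in [IMS2], was applied to KPZ models in [IMS3], and was generalized in [HW]. Those works concern stochastic dynamics with special initial data. Here the same symmetric functions govern a unitary evolution, and the initial state is arbitrary.

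GHD was proposed in 2016 [CDY, BCDF] and has been tested in cold atom experiments on the Lieb–Liniger gas [SBDD]. Its usual derivation assumes that the gas is locally in a generalized Gibbs ensemble. The formula (1.4) for currents in Bethe eigenstates was obtained in [BPP].

Proofs at the level of the dynamics are known for several classical systems: hard rods [BDS], the box-ball system [CS], and the Toda lattice, for which Aggarwal [Ag1, Ag2] proved a scattering relation and the effective velocities at thermal equilibrium. For quantum systems, Nachtergaele and Yau [NY] derived the Euler equations under an ergodicity hypothesis, among other assumptions. We know of no earlier proof of GHD for a quantum gas with a nonconstant scattering shift.

The classical part of our argument is not new. The linearization (1.5) of the GHD equation is due to Doyon, Spohn and Yoshimura [DSY]. Hübner and Doyon [HD] used it to prove existence and uniqueness for that equation. The closest work is by Doyon and Hübner [DH], who obtained the particle system (2.4) below from Lieb–Liniger wave packets by a non-rigorous stationary phase argument. Such particle systems and their convex structure are studied in [DHY]. The phase space densities $|Vg|^2$ are Husimi functions, which we use as in [FLS].

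Our contribution is the passage from the quantum gas to this classical system. It consists of estimates that are uniform over all $N$-particle states, and of the identification of the local rapidity distribution.

### 1.3 Outline

Section 2 introduces the Bethe transform, an expansion of restricted Cauchy sums, the wave packet estimate and the inverse of $\Lambda$. Section 3 reduces Theorems 1.2 and 1.3(a) to an operator estimate, which follows from Lemma 3.3(i)–(iii). Section 4 proves Theorem 1.3(b) and discusses initial states. Appendix A treats the local conserved densities. Appendix B proves the wave packet estimate.

## 2 Bethe transforms, restricted Cauchy sums and wave packets

Constants $C$ may depend on $q$ or $c$, on $\tau$ and on the cuts, but not on $N$ or the state. Measures carry the weak topology. Outside (1.2), $\operatorname{sgn}0=0$.

### 2.1 The Bethe transform

A function of $\theta\in\Theta^n$ acts on $L^2(\mathbb X^n)$ as a Fourier multiplier, the plane waves being $e^{\mathrm i\theta\cdot x}$. Let $A_n$ be the orthogonal projection onto antisymmetric functions. With $z_j=e^{\mathrm i\theta_j}$, define for the two models respectively

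$$
U_n=\prod_jz_j^{-\lfloor n/2\rfloor}\prod_{i<j}\frac{z_i-qz_j}{|z_i-qz_j|},\qquad
U_n=\prod_{i<j}\frac{c+\mathrm i(\theta_i-\theta_j)}{|c+\mathrm i(\theta_i-\theta_j)|}.
$$

For $q$-bosons put $\omega_n(x)=\mathbf 1_{W_n}(x)/\prod_s[m_s]!$, where $m_s$ is the number of coordinates of $x$ equal to $s$ and $[m]!=[1]\cdots[m]$. For the Lieb–Liniger gas put $\omega_n=\mathbf 1_{W_n}$. In both cases $0\le\omega_n\le1$. Let $\chi_n=(n!\,\omega_n)^{1/2}$.

**Proposition 2.1** ([Ma, vDE] for $q$-bosons, [Ga, HO] for Lieb–Liniger). *The map $g\mapsto\chi_nU_ng$ is unitary from $A_nL^2(\mathbb X^n)$ onto $L^2(W_n)$, and it intertwines $\sum_jE(\theta_j)$ with $H$.*

For $q$-bosons this is the orthogonality on the torus and the Pieri rule for the Hall–Littlewood polynomials

$$
P^{\rm HL}_x(z)=\omega_n(x)\sum_{\sigma\in S_n}\sigma\Big(z^x\prod_{i<j}\frac{z_i-qz_j}{z_i-z_j}\Big).
$$

For the Lieb–Liniger gas it is the Plancherel theorem for the Bethe eigenfunctions. The inverse map is $\mathcal B_n=A_nU_n^*\chi_n$.

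We use three properties. The first restates unitarity, and the other two are read off from the formulas for $U_n$.

- **(P1)** $A_nU_n^*\omega_nU_nA_n=A_n/n!$.
- **(P2)** If $J$ is a set of consecutive labels, then $U_n(\theta)/U_{|J|}(\theta_J)$ is symmetric in the variables $\theta_J$.
- **(P3)** $U_N=e^{\mathrm i\Phi}$, where $\partial_j\Phi-\frac12\sum_i\operatorname{sgn}(i-j)K(\theta_i-\theta_j)$ is the constant $0$ or $-\frac12$.

### 2.2 Expansion of restricted Cauchy sums

Let $I$ be an interval, and let $I^+$ and $I^-$ be the parts of the line to its right and to its left. In the fermionic representation, the projection onto the event that all $n$ bosons lie in $I$ is

$$
\Pi_{n,I}=n!\,A_nU_n^*\,\omega_n\mathbf 1_{I^n}\,U_nA_n .
$$

For $q$-bosons its kernel is, up to explicit factors, the restricted Cauchy sum $\sum_{x\in W_n\cap I^n}\omega_n(x)^{-1}P^{\rm HL}_x(\bar z)P^{\rm HL}_x(z')$. When $I=[0,\infty)$, this is a case of the sum that [IMS1, Section 4] relates to (1.1). We need an expansion in the particles lying *outside* $I$, in the spirit of a Fredholm series. The inversion used in its proof is of the kind found in Langlands' combinatorial lemma.

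**Proposition 2.2.** *We have*
$$
\Pi_{n,I}=\sum_{l+m\le n}A_nU_n^*\,w_{l,m}\,U_nA_n. \tag{2.1}
$$
*Here $w_{l,m}(x)$ depends only on the first $l$ and the last $m$ coordinates. It vanishes unless the first $l$ lie in $I^+$ and the last $m$ lie in $I^-$. Moreover $|w_{l,m}|\le2^nn!$.*

*Proof.* Consider sequences $F=(F_n)_{n\ge0}$ of functions on $\mathbb X^n$, with the associative product
$$(F\star G)_n(x)=\sum_{l=0}^nF_l(x_1,\dots,x_l)\,G_{n-l}(x_{l+1},\dots,x_n).$$
Let $\omega^I$ and $\omega^\pm$ be obtained from $\omega=(\omega_n)$ by restricting all coordinates to $I$ and to $I^\pm$. An ordered configuration splits in exactly one way into its parts in $I^+$, $I$ and $I^-$. Hence $\omega=\omega^+\star\omega^I\star\omega^-$.

The sequence $\omega^\pm$ has the inverse $\alpha^\pm=\sum_{t\ge0}(1-\omega^\pm)^{\star t}$. Its component $\alpha^\pm_l$ is supported in $(I^\pm)^l$. It is a signed sum over the compositions of $l$, so $|\alpha_l^\pm|\le2^l$. We obtain
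$$
\omega_n\mathbf 1_{I^n}=\sum_{l+n'+m=n}\alpha^+_l\otimes\omega_{n'}\otimes\alpha^-_m .
$$

Fix one term. Let $\alpha=\alpha_l^+\otimes1\otimes\alpha_m^-$, and let $A_{n'}$ and $U_{n'}$ act on the middle variables, so that they commute with $\alpha$. By (P2), $U_n=U_{n'}U'$ where $U'$ commutes with $A_{n'}$. Since $A_n=A_{n'}A_n$, property (P1) gives
$$
\begin{aligned}
A_nU_n^*\,\alpha\,\omega_{n'}U_nA_n
&=A_nU'^*\alpha\,\big(A_{n'}U_{n'}^*\omega_{n'}U_{n'}A_{n'}\big)U'A_n\\
&=\frac1{n'!}A_nU'^*\alpha\,U'A_n=\frac1{n'!}A_nU_n^*\,\alpha\,U_nA_n .
\end{aligned}
$$
Thus (2.1) holds with $w_{l,m}=(n!/n'!)\,\alpha$. ∎

### 2.3 Wave packets

For two $N$-tuples of points of $\mathbb R$, $\Theta$ or $\Omega$ put
$$d(p,p')=\frac1N\sum_j\min(1,|p_j-p_j'|),$$
where on $\Omega$ we add the distances in the two coordinates. Set $\varepsilon=N^{-1/4}$.

We call a family of vectors *negligible* if their norms are at most $e^{-N^{3/2}/C}$ for all large $N$, uniformly over the family. This property survives sums of polynomially many terms and operators of norm $e^{O(N\log N)}$.

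Fix $\tau$, and define
$$
\mathcal U=U_N\,e^{-\mathrm iN\tau\sum_jE(\theta_j)},\qquad
u_j(p)=y_j+\tau v(\xi_j)-\frac1{2N}\sum_i\operatorname{sgn}(i-j)K(\xi_i-\xi_j). \tag{2.2}
$$
The next proposition says that $\mathcal U$ moves the wave packet $e_p$ to the position $Nu(p)$. It is proved in Appendix B.

**Proposition 2.3.** *Let $B\subset\Omega^N$ be measurable and let $g=V^*\varphi$, where $\varphi\in L^2(B)$ and $\|\varphi\|\le1$.*

(i) *If $D\subset\mathbb X^N$ satisfies $d(x/N,u(p))>3\varepsilon$ for all $x\in D$ and $p\in B$, then $\mathbf 1_D\,\mathcal Ug$ is negligible.*

(ii) *If $Z\subset\Theta^N$ satisfies $d(\theta,\xi)>3\varepsilon$ for all $\theta\in Z$ and $(y,\xi)\in B$, then $\mathbf 1_Z(\theta)g$ is negligible.*

Call a probability measure on $\Omega$ *admissible* if it has a density bounded by $1/2\pi$.

**Lemma 2.4.** *Every subsequential limit in law of $f_N$ is almost surely admissible.*

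*Proof.* By the Pauli principle, contracting an antisymmetric unit $N$-tensor with a vector $e$ gives an antisymmetric tensor of norm at most $\|e\|/\sqrt N$. Also $\|e_{y,\xi}\|\to1$ uniformly. For fixed $n$, the joint density of $p_1,\dots,p_n$ is therefore at most $(1+o(1))(2\pi)^{-n}$.

Hence a limit $f$ satisfies $\mathbb E f(A)^n\le(|A|/2\pi)^n$ for every open set $A$. Letting $n\to\infty$ gives $f(A)\le|A|/2\pi$ almost surely. Apply this to all finite unions of open rational boxes. ∎

### 2.4 The change of coordinates

For $p=(y,\xi)\in\Omega^N$ write $K_{ij}=K(\xi_i-\xi_j)$. Let $X(p)\in\mathbb R^N$ be the minimizer of the strictly convex function
$$
\frac12\sum_j(X_j-y_j)^2+\frac1{2N}\sum_{i<j}K_{ij}|X_i-X_j| . \tag{2.3}
$$
Equivalently, $X(p)$ is the unique vector such that
$$
y_j=X_j+\frac1{2N}\sum_iK_{ij}s_{ji} \tag{2.4}
$$
for some antisymmetric array $s_{ji}\in[-1,1]$ with $s_{ji}=\operatorname{sgn}(X_j-X_i)$ whenever $X_j\ne X_i$.

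**Lemma 2.5.** *We have $d(X(p),X(p'))\le C\,d(p,p')$. If $\xi=\xi'$, then also $\sum_j(X_j-X_j')^2\le\sum_j(y_j-y_j')^2$.*

*Proof.* Let $\delta=d(p,p')$ and $J=\{j:|p_j-p_j'|<1\}$. At most $\delta N$ labels lie outside $J$. Subtracting the two systems (2.4), we get for $j\in J$
$$
X_j-X_j'+\frac1{2N}\sum_{i\in J}K_{ij}(s_{ji}-s'_{ji})=r_j ,
$$
where $\sum_{j\in J}|r_j|\le C\delta N$ because $K$ is bounded and Lipschitz.

Multiply by $\sigma_j=\operatorname{sgn}(X_j-X'_j)$ and sum over $J$. The interaction term becomes
$$\frac1{4N}\sum_{i,j\in J}K_{ij}(s_{ji}-s_{ji}')(\sigma_j-\sigma_i).$$
It is nonnegative, since $\sigma_j>\sigma_i$ implies $X_j-X_i>X_j'-X_i'$ and hence $s_{ji}\ge s'_{ji}$. Thus $\sum_{j\in J}|X_j-X'_j|\le C\delta N$, which gives the first claim.

For the second claim use all labels, take $\sigma_j=X_j-X_j'$, and apply the Cauchy–Schwarz inequality. ∎

Define
$$\Gamma\Big(\frac1N\sum_j\delta_{(y_j,\xi_j)}\Big)=\frac1N\sum_j\delta_{(X_j(p),\xi_j)}.$$
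Repeating every point the same number of times does not change the solution of (2.4). So $\Gamma$ is well defined on finitely supported measures with rational weights. By Lemma 2.5 it is Lipschitz for the transport distance with cost $\min(1,|\cdot|)$. That distance is complete and metrizes weak convergence. Hence $\Gamma$ extends continuously to all probability measures on $\Omega$.

**Lemma 2.6.** (i) *$\Gamma\Lambda\rho=\rho$ for every $\rho$.* (ii) *$\Lambda\Gamma f=f$ for every admissible $f$.*

*Proof.* (i) Sample independent points $(x_j,\xi_j)$ from $\rho$. Put $s_{ji}=\operatorname{sgn}(x_j-x_i)$, breaking ties by independent uniform marks attached to the points. Define $y$ by (2.4) with $X=x$. By the law of large numbers, the empirical measure of $(y_j,\xi_j)$ tends to $\Lambda\rho$ and that of $(x_j,\xi_j)$ tends to $\rho$. The claim follows from the continuity of $\Gamma$.

(ii) Let $\rho=\Gamma f$, and take configurations $p$ whose empirical measures tend to $f$. Along a subsequence, the empirical measure of the triples $(y_j,X_j,\xi_j)$ tends to a law $\mathsf P$ with marginals $f$ and $\rho$.

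By (2.4), $y_j$ lies between $Y^-_\mu(X_j,\xi_j)$ and $Y^+_\mu(X_j,\xi_j)$, where $\mu$ is the empirical measure of $(X_j,\xi_j)$. As functions of $(\mu,x,\theta)$, $Y^+$ is upper semicontinuous and $Y^-$ is lower semicontinuous. Therefore
$$Y_\rho^-(x,\theta)\le y\le Y^+_\rho(x,\theta)\qquad \mathsf P\text{-almost surely}.$$

This determines $y$ unless $m=\rho(\{x\}\times\Theta)>0$. For such an $x$, the inequalities define a band in the $(y,\theta)$-plane of area $m\int K=2\pi m$. The part of $\mathsf P$ with this value of $x$ projects to a measure on the band which has mass $m$ and is bounded by $f$. Since $f$ is admissible, its density must equal $1/2\pi$ on the band. So, given $(x,\theta)$, the variable $y$ is uniform. This means $f=\Lambda\rho$. ∎

## 3 Equivalence of the two measurements

In this section we fix $\tau$ and the cuts. Let $\overline\Omega$ be the compactification of $\Omega$ obtained by adding $\pm\infty$ to each factor $\mathbb R$, metrized through $\arctan$. We add $+\infty$ to $I_0$ and $-\infty$ to $I_r$. Distances between measures are bounded Lipschitz distances on the compactified spaces.

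For $p\in\Omega^N$ we now write
$$X=X(T_\tau p),\qquad \mu_\tau(p)=\frac1N\sum_j\delta_{(X_j,\xi_j)}.$$

### 3.1 Restating the main theorems as an operator estimate

Let $k=(k_0,\dots,k_r)$ have sum $N$, and split the labels into consecutive blocks $J_0,\dots,J_r$ of these sizes. Let $A_k$, $U_k$, $\chi_k$ be the tensor products of $A_{k_b}$, $U_{k_b}$, $\chi_{k_b}$. Put
$$
D_k=\{x\in W_N:\ x_j/N\in I_b\text{ for all }b\text{ and }j\in J_b\},\qquad
\mathcal J_k=A_kU_k^*\chi_k\,\mathbf 1_{D_k}\,\chi_N\,\mathcal U .
$$

If $g=\mathcal B_N\psi$, then $\chi_N\mathcal Ug=e^{-\mathrm iN\tau H}\psi$. Thus $\mathcal J_kg$ is the part of the evolved state with particle numbers $k$, after the Bethe transform in each interval. The map $\mathcal J=\bigoplus_k\mathcal J_k$ is an isometry on antisymmetric functions. On the $k$-th summand we put $\nu_b=\frac1N\sum_{j\in J_b}\delta_{\theta_j}$. The bosonic measurement at time $N\tau$ then has the law
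$$\mathbb P(\nu\in O)=\|\mathbf 1_{\nu\in O}\,\mathcal Jg\|^2 .$$

**Theorem 3.1.** *Let $\mathcal C$ be a compact set of probability measures on $\overline\Omega$ which give no mass to the lines $x=a_b$. Let $O$ be an open set containing $R(\mathcal C)$, let $\delta_N\to0$, and put*
$$B=\{p:\operatorname{dist}(\mu_\tau(p),\mathcal C)<\delta_N\}.$$
*Then the vectors $\mathbf 1_{\nu\notin O}\,\mathcal JV^*\varphi$, with $\varphi\in L^2(B)$ antisymmetric and $\|\varphi\|\le1$, are negligible.*

We first deduce the main results from it.

**Corollary 3.2.** *Sample $p$ from a sequence of states as in Section 1.1. Suppose that $\mu_\tau(p)$ converges in law to a random probability measure $\rho$ on $\overline\Omega$, which almost surely gives no mass to the lines $x=a_b$. Then the measurement $\nu$ at time $N\tau$ converges in law to $R(\rho)$.*

*Proof.* Let $O$ be open and let $\mathcal C$ be as in Theorem 3.1. If $\delta_N\to0$ slowly enough, then $\liminf\mathbb P(p\in B)\ge\mathbb P(\rho\in\mathcal C)$.

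For a pure state put $g=\mathcal B_N\psi$ and $\varphi=\mathbf 1_BVg$. By Theorem 3.1,
$$
\|\varphi\|^2=\langle g,V^*\varphi\rangle=\langle\mathcal Jg,\mathcal JV^*\varphi\rangle\le\big(\|\mathbf 1_{\nu\in O}\mathcal Jg\|+o(1)\big)\|\varphi\| .
$$
Hence $\mathbb P(p\in B)\le\mathbb P(\nu\in O)+o(1)$. The error is uniform in $\psi$, so this also holds for mixed states.

Taking the supremum over $\mathcal C$ and using inner regularity gives $\liminf\mathbb P(\nu\in O)\ge\mathbb P(R(\rho)\in O)$. Since $O$ was an arbitrary open set, the claim follows. ∎

*Proof of Theorems 1.2 and 1.3(a).* The map $\Lambda$ is injective by Lemma 2.6(i).

Suppose that $f_N\to f$ in law. Then $f$ is admissible by Lemma 2.4. So is $T_\tau f$, because $T_\tau$ preserves Lebesgue measure. By continuity, $\mu_\tau(p)=\Gamma T_\tau f_N$ converges in law to $\rho_\tau:=\Gamma T_\tau f$. By Corollary 3.2, $\rho_\tau$ is the profile at time $N\tau$. Lemma 2.6(ii) gives $\Lambda\rho_\tau=T_\tau f$. In particular $f=\Lambda\rho_0$, and (1.5) follows.

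It remains to show that $f_N$ converges if the states have a profile $\rho$. By compactness, $\mu_0(p)$ has subsequential limits in law on $\overline\Omega$. Let $\tilde\rho$ be one of them. By Corollary 3.2, $R(\tilde\rho)$ and $R(\rho)$ have the same law for all cuts chosen outside a countable set. Refining the cuts shows that $\tilde\rho$ and $\rho$ have the same law. Thus $\mu_0(p)\to\rho$ in law, as measures on $\Omega$.

Since $|y_j-X_j(p)|\le\|K\|_\infty$, the sequence $f_N$ is tight. Any subsequential limit $f$ is admissible, and $\Gamma f$ has the law of $\rho$. Therefore $f=\Lambda\Gamma f$ has the law of $\Lambda\rho$, and $f_N$ converges. ∎

We turn to Theorem 3.1. There are polynomially many $k$, so it suffices to treat each one, with uniform bounds. Let
$$
G=\Big\{p\in B:\ \frac1N\sum_b\sum_{j\in J_b}\min\big(1,\operatorname{dist}(X_j,I_b)\big)\le\sqrt\varepsilon\Big\}.
$$
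Split $V^*\varphi=g'+g''$, where $g'=V^*\mathbf 1_G\varphi$ and $g''=V^*\mathbf 1_{B\setminus G}\varphi$.

The set $G$ is invariant under permutations within the blocks, so $A_kg'=g'$. By (P2), $U_k^*\mathcal U$ commutes with $A_k$. On $D_k$ we have $\chi_N=M\chi_k$, where $M^2=N!/\prod_bk_b!$. Hence Proposition 2.2 gives
$$
\mathcal J_kg'=M\Big(\bigotimes_b\Pi_{k_b,NI_b}\Big)U_k^*\,\mathcal Ug'=\sum_wA_kU_k^*\,w\,\mathcal Ug' . \tag{3.1}
$$
The sum runs over polynomially many functions $w=M\bigotimes_bw_{l_b,m_b}$, each bounded by $e^{O(N\log N)}$. Let $J(w)$ consist of the first $l_b$ and the last $m_b$ labels of each block $J_b$. The function $w$ depends only on the coordinates with labels in $J(w)$.

**Lemma 3.3.** *There is a sequence $\eta_N\to0$, independent of $k$ and $\varphi$, such that the following hold.*

(i) *$\mathcal J_kg''$ is negligible.*

(ii) *If $|J(w)|>\eta_NN$, then $w\,\mathcal Ug'$ is negligible.*

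(iii) *If $|J(w)|\le\eta_NN$, then $\mathbf 1_{\nu\notin O}\,w\,\mathcal Ug'$ is negligible.*

*Proof of Theorem 3.1.* The multiplier $\mathbf 1_{\nu\notin O}$ commutes with $A_k$ and with $U_k^*$. So the theorem follows from (3.1) and Lemma 3.3. ∎

### 3.2 Proof of Lemma 3.3(i)

Suppose that $x\in D_k$ and $p\in B$ satisfy $d(x/N,u(p))\le3\varepsilon$. Define $p'=(y',\xi)$ by
$$y_j'=\frac{x_j}N+\frac1{2N}\sum_i\operatorname{sgn}(i-j)K_{ij}.$$
Since $x_1\ge\dots\ge x_N$, the array $s_{ji}=\operatorname{sgn}(i-j)$ is allowed in (2.4). Hence $X(p')=x/N$.

By (2.2), $d(T_\tau p,p')=d(u(p),x/N)\le3\varepsilon$. Lemma 2.5 gives $d(X,x/N)\le C\varepsilon$, and so $p\in G$ for large $N$.

Thus Proposition 2.3(i) applies to $D_k$ and $B\setminus G$, and $\mathbf 1_{D_k}\mathcal Ug''$ is negligible. Since $\chi_k\chi_N\le N!$, the claim follows. ∎

### 3.3 Proof of Lemma 3.3(ii)

All the $o(\cdot)$ terms below are uniform in $k$, $w$, $p$ and $x$. As $\mathcal C$ is compact and its elements give no mass to the cuts,
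$$
\lim_{\delta\to0}\ \limsup_{N\to\infty}\ \sup_{p\in B}\ \frac1N\#\{j:\ |X_j-a_b|\le\delta\text{ for some }b\}=0. \tag{3.2}
$$

Call a label $j\in J_b$ *misplaced* if $X_j\notin I_b$. Then
$$
\text{every }p\in G\text{ has }o(N)\text{ misplaced labels.} \tag{3.3}
$$
Indeed, by the definition of $G$ at most $\varepsilon^{1/4}N$ labels have $X_j$ farther than $\varepsilon^{1/4}$ from their interval. For the other misplaced labels, $X_j$ is within $\varepsilon^{1/4}$ of a cut, and (3.2) applies.

By Proposition 2.3(i), $w\,\mathcal Ug'$ is negligible unless there are $p\in G$ and $x$ with
$$w(x)\ne0,\qquad d(x/N,u(p))\le3\varepsilon. \tag{3.4}$$
It suffices to show that (3.4) forces $|J(w)|=o(N)$. We can then let $\eta_N$ be the largest possible value of $|J(w)|/N$ under (3.4).

Comparing (2.2) with (2.4) for the configuration $T_\tau p$, we find
$$
u_j-X_j=\frac1{2N}\sum_iK_{ij}\big(s_{ji}-\operatorname{sgn}(i-j)\big). \tag{3.5}
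$$
In particular $|u_j-X_j|\le\|K\|_\infty$.

Let $L$ be the set of the last $m_b$ labels of $J_b$, and suppose it is not empty. Then $b<r$, and $w(x)\ne0$ implies $x_j/N\le a_{b+1}$ for $j\in L$. Sum (3.5) over $j\in L$. There are three kinds of terms.

- The terms with $i\in L$ cancel by antisymmetry.
- The terms with $i<\min L$ are nonnegative, because $s_{ji}+1\ge0$ and $K>0$.
- If $i>\max L$, then $i$ belongs to a later block. Unless $i$ or $j$ is misplaced, we have $X_j>X_i$ and the term vanishes.

Together with (3.3), this gives
$$\sum_{j\in L}(X_j-u_j)\le o(N). \tag{3.6}$$

Let $L'$ consist of those $j\in L$ which are not misplaced and satisfy $|u_j-x_j/N|\le\sqrt\varepsilon$. By (3.3) and (3.4), $|L\setminus L'|=o(N)$. For $j\in L'$ we have
$$0<X_j-a_{b+1}\le X_j-u_j+\sqrt\varepsilon .$$
Since the terms of (3.6) are bounded, it follows that $\sum_{j\in L'}(X_j-a_{b+1})=o(N)$. So, for each fixed $\delta>0$, all but $o(N)$ labels $j\in L$ satisfy $|X_j-a_{b+1}|\le\delta$. By (3.2), $m_b=|L|=o(N)$.

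For the first $l_b$ labels of $J_b$ we have $x_j/N>a_b$. The same argument with left and right exchanged gives $l_b=o(N)$. Hence $|J(w)|=o(N)$. ∎

### 3.4 Proof of Lemma 3.3(iii)

The map $R$ is continuous at every point of $\mathcal C$, so $R(\mathcal C)$ is compact. Choose $\delta>0$ such that its $2\delta$-neighborhood lies in $O$.

Let $\nu^\flat(\theta)$ be defined like $\nu(\theta)$, but with the labels in $J(w)$ omitted. The two differ by $O(\eta_N)$. Put
$$Z=\{\theta:\operatorname{dist}(\nu^\flat(\theta),R(\mathcal C))>\delta\}.$$
For large $N$, the set $Z$ contains $\{\nu\notin O\}$.

The operators $\mathbf 1_Z$ and $w$ act on disjoint sets of variables, so they commute. Also $\mathbf 1_Z$ commutes with the unitary multiplier $\mathcal U$. Therefore
$$
\|\mathbf 1_{\nu\notin O}\,w\,\mathcal Ug'\|\le\|\mathbf 1_Z\,w\,\mathcal Ug'\|\le\|w\|_\infty\|\mathbf 1_Zg'\| .
$$

Now let $p=(y,\xi)\in G$ and $d(\theta,\xi)\le3\varepsilon$. By (3.3), $\nu^\flat(\theta)$ is within $o(1)$ of $R(\mu_\tau(p))$. Since $p\in B$, the latter is within $o(1)$ of $R(\mathcal C)$. Hence $\theta\notin Z$ for large $N$. By Proposition 2.3(ii), $\mathbf 1_Zg'$ is negligible. ∎

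## 4 Comparison with generalized hydrodynamics

### 4.1 Proof of Theorem 1.3(b)

Fix a realization of $\rho_0$ for which $f=\Lambda\rho_0$ is admissible, and recall that $\rho_\tau=\Gamma T_\tau f$. Put $F(y,\theta)=\int_{-\infty}^yf(y',\theta)\,dy'$. For almost every $\theta$ this function is Lipschitz in $y$, with constant $1/2\pi$. Convolutions below are in $\theta$.

*Absolute continuity.* If $x<x'$, then $Y^+_\rho(x,\theta)<Y_\rho^-(x',\theta)$. Hence (1.5) shows that $\rho_\tau((-\infty,x]\times d\theta)$ has the density
$$
n(x,\tau,\theta)=F\big(\zeta(x,\tau,\theta),\theta\big),\qquad \zeta=Y^+_{\rho_\tau}(x,\theta)-\tau v(\theta). \tag{4.1}
$$
This is the integral form of GHD from [DSY, HD]. It implies
$$
\rho_\tau(I\times d\theta)\le\frac1{2\pi}\Big(|I|+\big(K*\rho_\tau(I\times\cdot)\big)(\theta)\Big)\,d\theta, \tag{4.2}
$$
first for intervals $I$ and then for Borel sets.

Let $I$ have Lebesgue measure zero, and put $\sigma=\rho_\tau(I\times\cdot)$. Then $\sigma\le K*\sigma/2\pi$. Both sides have the same mass, so they are equal. For the Lieb–Liniger gas the Fourier transform of $K/2\pi$ is $e^{-c|t|}$, which forces $\sigma=0$. So the spatial marginal of $\rho_\tau$ is absolutely continuous. In both models, (4.2) shows that $\rho_\tau$ has a density in $(x,\theta)$ wherever its spatial marginal has one.

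*The continuity equation.* Choose configurations $p\in\Omega^N$ whose empirical measures tend to $f$ and for which $\frac1N\sum_jv(\xi_j)^2$ is bounded. By Lemma 2.5 the paths $X_j(T_\tau p)$ are Lipschitz in $\tau$, and $\frac1N\sum_j\dot X_j^2$ is bounded.

The measures $\mathsf j_N=\frac1N\sum_j\dot X_j\delta_{(X_j,\xi_j)}\,d\tau$ satisfy $\partial_\tau\mu_\tau(p)+\partial_x\mathsf j_N=0$. For test functions $\phi$ supported in a fixed time interval, the Cauchy–Schwarz inequality gives
$$\Big|\int\phi\,d\mathsf j_N\Big|^2\le\mathrm{const}\int\phi^2\,d\mu_\tau(p)\,d\tau .$$
A subsequential limit $\mathsf j$ satisfies the same two relations with $\rho_\tau$ in place of $\mu_\tau(p)$. By the Riesz theorem, $\mathsf j=v^{\rm eff}\rho_\tau\,d\tau$, with $v^{\rm eff}$ square integrable on bounded time intervals. This is (1.3).

*The effective velocity.* We work on an open set of points $(x,\tau)$ where $\rho$ has a density. By (1.3), $\partial_xn=\rho$ and $\partial_\tau n=-\mathsf j$. The $\theta$-marginal of $\rho_\tau$ does not depend on $\tau$, so (1.2) gives
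$$\partial_x\zeta=1+K*\rho,\qquad\partial_\tau\zeta=-v-K*\mathsf j .$$
These functions are locally integrable. We may therefore apply to (4.1) the chain rule for a Lipschitz function of a Sobolev function. Almost everywhere it yields
$$\rho=f(\zeta,\theta)(1+K*\rho),\qquad\mathsf j=f(\zeta,\theta)(v+K*\mathsf j).$$
Where $\rho>0$ we get $v^{\rm eff}(1+K*\rho)=v+K*(v^{\rm eff}\rho)$, which is (1.4). ∎

**Remark 4.1.** Conversely, let $\rho$ be a smooth, rapidly decaying solution of (1.3)–(1.4) whose characteristics $\dot x=v^{\rm eff}$ exist for all times. The formulas for $\partial_x\zeta$ and $\partial_\tau\zeta$ show, as in [DSY], that $\zeta$ is constant along characteristics. So $\rho$ satisfies (1.5), and it is the solution selected by the quantum gas.

### 4.2 States that have a profile

Consider states with the two bounds in Remark 1.4. Along a subsequence, $\mu_0(p)$ converges in law to some $\rho$ on $\overline\Omega$. By Corollary 3.2, the bound on positions excludes mass at $x=\pm\infty$. For the Lieb–Liniger gas, the same corollary with no cuts and the bound on $\frac1N\sum_j\theta_j^2$ exclude mass at $\theta=\pm\infty$. So $\rho$ is a profile.

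Suppose in addition that the states of the Lieb–Liniger gas are products over cells of length $o(N)$, each with a definite number of particles. Then every such profile is deterministic. To see this, note that Section 3 is unchanged if the cuts are moved by $o(1)$, so we may place them on cell boundaries. The components of $R(\rho)$ are then independent.

Fix a bounded continuous function $\phi$ on $\Theta$ and a bounded interval $I$, and divide $I$ into small intervals $I'$. By independence, the variance of $\int_{I\times\Theta}\phi\,d\rho$ is at most
$$\|\phi\|_\infty^2\ \mathbb E\sum_{I'}\rho(I'\times\Theta)^2 .$$
This tends to zero with the mesh, because $\rho$ has a density by Section 4.1.

## A Local conserved densities of the $q$-boson gas

In the orthonormal basis of occupation numbers, the Pieri rule [Ma, III (3.2)] says that the multiplier $\prod_j(1+te^{-\mathrm i\theta_j})$ acts on the bosons as
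$$
\sum_{(k_s)}\ \prod_s\frac{t^{k_s}}{[k_s]!}\ \prod_s(b_{s+1}^*)^{k_s}\prod_sb_s^{k_s};
$$
see also [vDE]. The sum is over finitely supported sequences of nonnegative integers.

Replace $t^{k_s}$ by $t_s^{k_s}$. When $t_s=0$, the series is a product of two commuting series, one in the variables to the left of $s$ and one in those to the right. So each monomial in its formal logarithm involves a set of consecutive variables $t_s$. Taking the part of degree $m\ge1$, we find
$$
\mathcal B_N^*\Big(\sum_je^{-\mathrm im\theta_j}\Big)\mathcal B_N=\sum_{s\in\mathbb Z}Q_m(s).
$$
Here the $Q_m(s)$ are translates of one bounded operator, independent of $N$. The operator $Q_m(s)$ acts on the sites $s,\dots,s+m$ and vanishes when they are empty. Let $Q_0(s)$ be the occupation number of the site $s$.

**Proposition A.1.** *A sequence of states has the deterministic profile $\rho$ if and only if*
$$
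\frac1N\sum_{s\in NI}Q_m(s)\longrightarrow\int_{I\times\Theta}e^{-\mathrm im\theta}\,d\rho
$$
*in mean square, for all $m\ge0$ and all intervals $I$ whose endpoints carry no mass of $\rho$.*

Here $Q\to\gamma$ in mean square means that the expectation of $(Q-\gamma)^*(Q-\gamma)$ tends to zero.

*Proof.* The observable $N\int e^{-\mathrm im\theta}d\nu_b$ is $\sum_sQ_m(s)$, applied to the particles of $NI_b$ with all other sites empty. This differs from $\sum_{s\in NI_b}Q_m(s)$ by a bounded number of bounded terms. So the condition says that every Fourier coefficient of every $\nu_b$ converges in mean square to that of $\rho(I_b\times\cdot)$. On the circle this is equivalent to Definition 1.1. ∎

For example, take basis states $|x\rangle$ with $\frac1N\sum_j\delta_{x_j/N}\to\sigma$, where $\sigma$ is a probability measure. For $m\ge1$, at most $(m+1)N$ of the vectors $Q_m(s)|x\rangle$ are nonzero, and two of them are orthogonal when $|s-s'|>m$. Any sum of them therefore has norm $O(\sqrt N)$. Hence the profile is $\sigma\otimes d\theta/2\pi$.

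## B Decay estimates of wave packets

We prove Proposition 2.3. Let $S=\Phi-N\tau\sum_jE(\theta_j)$, so that $\mathcal U=e^{\mathrm iS}$, or else let $S=0$. The function $S$ is real on $\mathbb R^N$.

The functions $K'$ and $E''$ are holomorphic and bounded in a strip around the real axis. By (P3), $S$ is therefore holomorphic in a tube $|\operatorname{Im}\theta_j|\le\gamma_0$, with $\gamma_0>0$ independent of $N$. In this tube the absolute row sums of its Hessian are at most $CN$. The Hessian is symmetric, so its operator norm is at most $CN$.

**Lemma B.1.** *For $p=(y,\xi)$ and $p'=(y',\xi')$ put $m=y'-y+\nabla S(\xi)/N$, and let $h(t)=\min(t^2,|t|)$. Then*
$$
|\langle e_{p'},e^{\mathrm iS}e_p\rangle|\le C^N\exp\Big(-\frac NC\sum_j\big(h(m_j)+|\xi_j-\xi_j'|^2\big)\Big). \tag{B.1}
$$

*Proof.* For $\mathbb X=\mathbb R$, the left-hand side equals
$$
\Big(\frac N\pi\Big)^{N/2}\Big|\int_{\mathbb R^N}\exp\Big(\mathrm iS(\theta)+\mathrm iN\theta\cdot(y'-y)-\frac N2\sum_j(\theta_j-\xi_j)^2-\frac N2\sum_j(\theta_j-\xi_j')^2\Big)d\theta\Big| . \tag{B.2}
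$$
For $\mathbb X=\mathbb Z$, Poisson summation bounds it by the sum of (B.2) over all lifts of $\xi'$ to $\mathbb R^N$. Summing the right-hand side of (B.1) over the lifts only changes $C$. So it suffices to bound (B.2).

Shift the contours by putting $\theta=\xi+s+\mathrm i\eta$, with $s\in\mathbb R^N$ and $|\eta_j|\le\gamma_0$. With Euclidean norms, the Hessian bound gives
$$
\operatorname{Im}S(\theta)=\int_0^1\eta\cdot\operatorname{Re}\nabla S(\xi+s+\mathrm it\eta)\,dt\ \ge\ \eta\cdot\nabla S(\xi)-CN|\eta|(|s|+|\eta|).
$$
Hence the real part of the exponent in (B.2) is at most
$$
-N\eta\cdot m+C'N|\eta|^2-\frac N4|s|^2-\frac N2|s+\xi-\xi'|^2 ,
$$
which in turn is at most
$$
-N\eta\cdot m+C'N|\eta|^2-\frac N8|s|^2-\frac N{10}|\xi-\xi'|^2 .
$$
The Gaussian decay in $s$ justifies the shift.

Choose $\eta_j=\gamma\operatorname{sgn}(m_j)\min(1,|m_j|)$ with $\gamma=\min(\gamma_0,1/(2C'))$. Then
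$$-\eta\cdot m+C'|\eta|^2\le-\frac\gamma2\sum_jh(m_j).$$
Integrating over $s$ gives (B.1). ∎

*Proof of Proposition 2.3.* The kernel of $Ve^{\mathrm iS}V^*$ is $(N/2\pi)^N\langle e_{p'},e^{\mathrm iS}e_p\rangle$. Suppose that a set $B'\subset\Omega^N$ satisfies
$$
\sum_j\big(h(m_j)+|\xi_j-\xi_j'|^2\big)\ge N\varepsilon^2\qquad\text{for all }p'\in B',\ p\in B. \tag{B.3}
$$
On $B'\times B$, half of the exponent in (B.1) gives a factor $e^{-N^{3/2}/2C}$. The other half has integral at most $C^N$ over $p'$. It also has integral at most $C^N$ over $p$, as one sees by integrating first in $y$. By the Schur test, $\mathbf 1_{B'}Ve^{\mathrm iS}g$ is negligible.

Next let $\phi\in L^2(\mathbb X^N)$ be a unit vector, and sample $(y',\xi')$ from $|V\phi|^2$. Integrating out $\xi'$ shows that $y'$ has the law of $x/N$ plus independent noise, where $x$ is sampled from $|\phi|^2$. The noise has independent centered Gaussian coordinates of variance $1/(2N)$. Integrating out $y'$ shows that $\xi'$ is related in the same way to the momentum $\theta$ of $\phi$.

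For large $N$ the noise has $d$-size less than $\varepsilon$ with probability at least $1/2$. Hence, for every $\phi$,
$$
\|\mathbf 1_D\phi\|^2\le2\|\mathbf 1_{B_D}V\phi\|^2,\qquad\|\mathbf 1_Z\phi\|^2\le2\|\mathbf 1_{B_Z}V\phi\|^2, \tag{B.4}
$$
where $B_D=\{p':d(y',D/N)<\varepsilon\}$ and $B_Z=\{p':d(\xi',Z)<\varepsilon\}$.

For (i), take $e^{\mathrm iS}=\mathcal U$. By (P3) and (2.2), $m_j=y_j'-u_j(p)+O(1/N)$. For $p'\in B_D$ and $p\in B$ we have $d(y',u(p))>2\varepsilon$, and so $\sum_j\min(1,|m_j|)\ge N\varepsilon$. By the Cauchy–Schwarz inequality, (B.3) holds with $B'=B_D$.

For (ii), take $S=0$. For $p'\in B_Z$ and $p\in B$ we have $d(\xi',\xi)>2\varepsilon$, and so (B.3) holds with $B'=B_Z$.

In both cases the claim follows from (B.4) with $\phi=e^{\mathrm iS}g$. ∎
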